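\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=30mm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ab}{ab}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Units and the simple homotopy classification of $2$-complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

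\begin{abstract}
We construct finite $2$-complexes with finite fundamental group which are homotopy equivalent but not simple homotopy equivalent. The examples known previously, due to Metzler and Lustig, have infinite fundamental group. Our method is to attach a unit in a finite ring to each polarised complex and to compute how the automorphisms of the group act on it. A variant gives infinitely many simple homotopy types of finite $2$-complexes within one homotopy type, and infinitely many simple homotopy types of closed smooth $4$-manifolds within one $h$-cobordism class.
\end{abstract}

\maketitle

\section{Introduction}

A \textit{finite $2$-complex} is a connected finite CW-complex of dimension at most two, such as the complex of a finite group presentation. A homotopy equivalence $f : X \to Y$ of finite complexes has a torsion $\tau(f) \in \Wh(\pi_1(Y))$. We say that $X$ and $Y$ are \textit{simple homotopy equivalent}, written $X \simeq_s Y$, if $\tau(f)=0$ for some $f$. To prove that $X \not\simeq_s Y$, one must therefore control every homotopy equivalence, whichever isomorphism it induces on fundamental groups.

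Whether homotopy equivalent finite $2$-complexes are always simple homotopy equivalent was Problem D6 on Wall's list \cite{Wa79}. There are positive results for finite cyclic groups by Dyer--Sieradski \cite{DS73} and for finite abelian groups by Latiolais \cite{La86}. Counterexamples were eventually found by Metzler \cite{Me90} and Lustig \cite{Lu91}, in both cases over infinite groups. This left the following two questions, which are recorded as open by Hofmann--Nicholson \cite[Section 1.3]{HoN25}.

\begin{question} \label{q:finite}
Are there finite $2$-complexes with finite fundamental group which are homotopy equivalent but not simple homotopy equivalent?
\end{question}

\begin{question} \label{q:infinite}
Can one homotopy type contain infinitely many simple homotopy types of finite $2$-complexes?
\end{question}

In this article we answer both questions affirmatively, as well as the analogue of the second for closed smooth $4$-manifolds.

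\subsection{Main results}

\begin{thmx} \label{thm:A}
For every $m \ge 2$, there is a finite metabelian group $G$ and there are $m$ finite $2$-complexes with fundamental group $G$ which are all homotopy equivalent but are pairwise not simple homotopy equivalent.
\end{thmx}

The examples are explicit. Let $p \ge 5$ be prime, let $q = 2^p-1$ and let $d \ge 4$. Put $V = (\Z/q)^d$ and $G = V \rtimes C_p$, where a generator $g$ of $C_p$ acts as multiplication by $2$. For an integer $s$ coprime to $q$, let $X_s$ be the complex of the presentation
\[
\PP_s = \left\langle\, g, a_1, \dots, a_d \ \middle|\
\begin{array}{l}
g a_i g^{-1} a_i^{-2} \quad (1 \le i \le d), \\[1mm]
{[a_i,a_j]} \quad (i<j \text{ and } (i,j) \ne (1,2),(3,4)), \\[1mm]
{[a_3,a_4]}[a_1,a_2]^{-1}, \quad [a_1,a_2]^s g^{-p}
\end{array}
\right\rangle .
\]
We show in Lemma \ref{lemma:presents} that $\PP_s$ presents $G$. Let $\psi : \Z G \to \Z/q$ be the ring homomorphism with $\psi(a_i)=1$ and $\psi(g)=4$, and consider the subgroups
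\[ T = \{ \pm 2^i : i \in \Z\} \ \le \ U = \psi(\Z[C_p]^\times) \ \le \ (\Z/q)^\times. \]
We deduce Theorem \ref{thm:A} from the following classification, by showing that $|U/T| \ge (p-1)/2$.

\begin{thmx} \label{thm:B}
Suppose that $x^{d-1} \in T$ for all $x \in (\Z/q)^\times$, and let $s, s'$ be coprime to $q$. Then:
\begin{enumerate}[\normalfont (i)]
\item $X_s \simeq X_{s'}$ if and only if $s/s' \in U$.
\item $X_s \simeq_s X_{s'}$ if and only if $s/s' \in T$.
\end{enumerate}
\end{thmx}

\begin{remark}
(a) The hypothesis holds for $p=5$ and $d=4$, since $T$ is then the group of cubes in $(\Z/31)^\times$. Here $3 \in U \setminus T$, so $X_1$, $X_3$ and $X_9$ have one homotopy type and three simple homotopy types. They come from presentations of $(\Z/31)^4 \rtimes C_5$ with five generators and ten relators.

\noindent (b) The candidates proposed in \cite{HoN25} are presentations of quaternion groups. We do not decide whether those also give examples.
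\end{remark}

The \textit{double} $M(X)$ of a finite $2$-complex $X$ is the boundary of a smooth regular neighbourhood of $X$ in $\R^5$. It is a closed orientable smooth $4$-manifold with the same fundamental group as $X$. In Section \ref{section:infinite} we prove:

\begin{thmx} \label{thm:C}
There is an infinite family of finite $2$-complexes $Y_k$ such that:
\begin{enumerate}[\normalfont (i)]
\item The $Y_k$ are all homotopy equivalent, but are pairwise not simple homotopy equivalent.
\item The closed smooth $4$-manifolds $M(Y_k)$ are all smoothly $h$-cobordant, and so homotopy equivalent, but are pairwise not simple homotopy equivalent.
\end{enumerate}
\end{thmx}

\subsection{Computing the action of $\Aut(G)$}

Our strategy resembles that of Nicholson's work on groups with periodic cohomology \cite{Ni20}. He first converts polarised homotopy types into projective modules. He then shows that $\Aut(G)$ acts on these by twisting, corrected by a character which records its action on cohomology. Finally he computes the orbits as cosets of units in a finite quotient of $\Z G$.

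We carry out three analogous steps for based chain complexes. Our groups do not have periodic cohomology. Instead we choose a homomorphism $\varphi : \Z G \to R$ to a commutative ring over which $\pi_2(X)$ is invisible, so that the chain complex of $X$ over $R$ is determined by $G$ up to homotopy. Two such polarised complexes differ by a torsion $\tau_\varphi(X,Y)$, and an automorphism $\theta$ acts by
\[ \tau_\varphi(\theta X,Y) = (\theta_R)_*\tau_\varphi(X,Y) + \tau_\varphi(\theta Y,Y), \]
where $\theta_R$ is the induced automorphism of $R$. In Theorem \ref{thm:B}, the twisting is trivial and the correction term is the character $\det(\theta|_V)^{d-1}$. In Theorem \ref{thm:C}, the correction term vanishes in $SK_1(R)$ and it is the twisting which has to be understood.

The main difficulty is to find suitable presentations. The Whitehead torsions we use come from an element $g$ of finite order $n$, so we need $\varphi(g) \ne 1$. However, a relator $g^n$ produces a spherical class with coefficient $g-1$, and this is visible over $R$. We avoid it by merging the relator $g^n$ with a commutator.

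\subsection{Relation to earlier work}

\subsubsection*{Finite $2$-complexes}

Detecting torsion over a quotient of $\Z G$ which kills the coordinates of $\pi_2(X)$ is an idea of Lustig \cite{Lu91}, and Section \ref{ss:cockcroft} is a version of his method. Varying an exponent in a commutator relator goes back to Metzler \cite{Me76}. The groups $V \rtimes C_p$ are of the type used by Swan \cite{Sw65} to show that finite groups need not be efficient. Merging relators is a familiar way to improve deficiency (see, for example, \cite{HLM85}). Proposition \ref{prop:realise} adapts the realisation method of Metzler \cite{Me90}, with $\Z^4$ in place of his finite free factors.

\subsubsection*{Four-manifolds}

Nagy--Nicholson--Powell \cite{NNP23} used Nil groups to construct infinite families of closed manifolds which are homotopy equivalent but pairwise not simple homotopy equivalent, in every even dimension $n \ge 4$. Their examples are smooth for $n \ge 6$ and topological for $n=4$ (see also \cite{Ni26}). Smooth $4$-manifolds with finite fundamental group were recently studied by Kasprowski--Nicholson \cite{KN26}. A finite group cannot give an infinite family, since it admits only finitely many closed $4$-manifolds with a given Euler characteristic up to homeomorphism \cite[Corollary 1.5]{HK88}. To our knowledge, Theorem \ref{thm:C} gives the first infinite family of smooth examples in dimension four. The use of doubles to pass from $2$-complexes to $4$-manifolds is due to Kreck--Schafer \cite{KS84} (see also \cite{HaN24}).

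\subsection*{Conventions}

We write $[x,y]=xyx^{-1}y^{-1}$. Complexes are connected and based, and maps are based and cellular. The torsion of an isomorphism $f$ of based chain complexes is $\sum_i (-1)^i [f_i]$. We use the standard properties of torsion \cite{Co73} without further comment.

\section{Torsion of polarised $2$-complexes} \label{section:torsion}

\subsection{Preliminaries on relation modules} \label{ss:relation}

Let $X$ be the complex of a finite presentation of $G = F/K$, where $F$ is free. The \textit{relation module} $L = K^{\ab}$ is a left $\Z G$-module under conjugation. The Fox derivatives identify $L$ with the kernel of $C_1(\wt X) \to C_0(\wt X)$, and there is an exact sequence
\[ 0 \to \pi_2(X) \to C_2(\wt X) \to L \to 0 \]
in which each $2$-cell maps to the class of its relator. For a right $\Z G$-module $R$, we have
\begin{equation} \label{eq:hopf}
H_2(G;R) = \Ker\big(R \otimes_{\Z G} L \to R \otimes_{\Z G} C_1(\wt X)\big),
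\end{equation}
and the natural map $H_2(X;R) \to H_2(G;R)$ is induced by $C_2(\wt X) \to L$.

\begin{lemma} \label{lemma:realise-chain}
Let $X$, $X'$ be the complexes of two finite presentations with the same generators and the same kernel $K$. If $f_2 : C_2(\wt X) \to C_2(\wt X')$ is a $\Z G$-isomorphism which commutes with the maps to $L$, then there is a homotopy equivalence $X \to X'$ with torsion $[f_2]$.
\end{lemma}

\begin{proof}
The identity of the $1$-skeleton extends to a map $X \to X'$. On each $2$-cell, the induced chain map differs from $f_2$ by an element of $\pi_2(X')$. Altering the map on each $2$-cell by this element gives a map which induces $f_2$. It is an isomorphism on $\pi_1$ and on the chain complexes of the universal covers, and so is a homotopy equivalence with torsion $[f_2]$.
\end{proof}

\subsection{Cockcroft complexes} \label{ss:cockcroft}

A \textit{polarised} complex is a complex $X$ together with an isomorphism $\rho : \pi_1(X) \to G$. A map is \textit{polarised} if it respects these isomorphisms. For $\theta \in \Aut(G)$, let $\theta X$ denote $X$ with the polarisation $\theta \circ \rho$. Thus a map $X \to X'$ which induces $\theta$ is a polarised map $\theta X \to X'$. There is a polarised map between any two polarised $2$-complexes.

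Fix a ring homomorphism $\varphi : \Z G \to R$ with $R$ commutative. For a polarised complex $X$, write
\[ C(X) = R \otimes_{\Z G} C_*(\wt X), \]
which is based by the cells of $X$. We say that a polarised finite $2$-complex $X$ is \textit{$\varphi$-Cockcroft} if the map $\pi_2(X) \to C_2(X)$ is zero.

Let $B$ be a $K(G,1)$ with $2$-skeleton $X$. The boundaries of its $3$-cells generate $\pi_2(X)$. Hence $X$ is $\varphi$-Cockcroft if and only if $\partial_3=0$ in $C(B)$, or equivalently if and only if $H_2(X;R) \to H_2(G;R)$ is an isomorphism. In particular, the condition depends only on the polarised homotopy type.

\begin{lemma} \label{lemma:unique}
Let $X$ be $\varphi$-Cockcroft and let $Z$ be a polarised complex of any dimension. Then any two polarised maps $Z \to X$ induce chain homotopic maps $C(Z) \to C(X)$.
\end{lemma}

\begin{proof}
The two maps become homotopic in $B$. Since $\partial_3=0$ in $C(B)$, the projection onto degrees at most two is a chain map $C(B) \to C(X)$, and it is left inverse to the inclusion.
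\end{proof}

Suppose that $X$ and $X'$ are both $\varphi$-Cockcroft, and choose polarised maps in both directions. By Lemma \ref{lemma:unique}, they induce mutually inverse chain homotopy equivalences between $C(X)$ and $C(X')$, which are independent of the choices up to chain homotopy. Let
\[ \tau_\varphi(X,X') \in K_1(R)/\pm\varphi(G) \]
be the torsion of the equivalence $C(X) \to C(X')$.

\begin{prop} \label{prop:properties}
Let $X$, $X'$ and $X''$ be $\varphi$-Cockcroft.
\begin{enumerate}[\normalfont (i)]
\item $\tau_\varphi(X,X'') = \tau_\varphi(X,X') + \tau_\varphi(X',X'')$.
\item If $f : X \to X'$ is a polarised homotopy equivalence, then $\varphi_*\tau(f) = \tau_\varphi(X,X')$.
\item Let $\theta \in \Aut(G)$ and suppose that $\varphi \circ \theta = \theta_R \circ \varphi$ for some $\theta_R \in \Aut(R)$. Then $\theta X$ and $\theta X'$ are $\varphi$-Cockcroft, and
\[ \tau_\varphi(\theta X,X') = (\theta_R)_*\tau_\varphi(X,X') + \tau_\varphi(\theta X',X'). \]
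\end{enumerate}
\end{prop}

\begin{proof}
Part (i) is the composition formula, and (ii) holds by definition. For (iii), note that $C(\theta X)$ is obtained from $C(X)$ by extension of scalars along $\theta_R$, and likewise for $X'$. This preserves the Cockcroft condition and gives $\tau_\varphi(\theta X,\theta X') = (\theta_R)_*\tau_\varphi(X,X')$. Now apply (i).
\end{proof}

We will compute these torsions on homology. Suppose that a based complex $C$ has based free homology $H$, regarded as a complex with zero differential. Let $j : H \to C$ be a chain homotopy equivalence which induces the identity on homology, and let $j' : H' \to C'$ be another such. If $f : C \to C'$ is a chain homotopy equivalence, then $f \circ j \simeq j' \circ H(f)$ and so
\begin{equation} \label{eq:homology}
\tau(f) = \sum_i (-1)^i [H_i(f)] + \tau(j') - \tau(j).
\end{equation}

\section{Polarised homotopy equivalences over finite groups} \label{section:polarised}

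In this section and the next, $p$, $q$, $d$, $V$, $G$ and $\psi$ are as in the introduction, and $\Lambda = \Z/q$. Since $q \equiv 1$ modulo each of $2$, $3$ and $p$, these three primes are units in $\Lambda$. The element $h = g^{(p+1)/2}$ has $\psi(h) = 2^{p+1}=2$, and so $\pm\psi(G) = T$.

Let $\Gamma$ be the group defined by all the relators of $\PP_s$ except the last. It does not depend on $s$. In $\Gamma$, write $c = [a_1,a_2] = [a_3,a_4]$. The first expression shows that $c$ commutes with $a_i$ for $i \ge 3$, and the second shows that it commutes with $a_1$ and $a_2$. Hence the following hold in $\Gamma$, for all $m,n \in \Z$:
\begin{equation} \label{eq:Gamma}
[a_1^m,a_2^n] = c^{mn}, \qquad g c g^{-1} = c^4, \qquad [g^p,a_i] = a_i^q.
\end{equation}

\begin{lemma} \label{lemma:presents}
If $s$ is coprime to $q$, then $\PP_s$ presents $G$, with $a_1, \dots, a_d$ the standard basis of $V$.
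\end{lemma}

\begin{proof}
Impose the relation $g^p = c^s$ on $\Gamma$. Then $g^p$ commutes with each $a_i$, so \eqref{eq:Gamma} gives $a_i^q=1$ and hence $c^q=1$. Also $c^s$ commutes with $g$, so $c^{3s}=1$. Since $3s$ is coprime to $q$, we get $c=1$ and $g^p=1$. We have now derived the usual defining relations of $V \rtimes C_p$. Conversely, all the relators of $\PP_s$ hold in that group.
\end{proof}

This polarises each $X_s$, and shows that all the $\PP_s$ have the same relation module $L$. Let $\varepsilon : \Z[C_p] \to \Z$ denote the augmentation.

\begin{prop} \label{prop:existence}
Let $u \in \Z[C_p]^\times$ satisfy $\varepsilon(u)=1$, and suppose that $s = \psi(u)s'$ in $\Lambda^\times$. Then there is a homotopy equivalence $X_s \to X_{s'}$ with torsion $[u] \in \Wh(G)$.
\end{prop}

\begin{proof}
Let $L_0 \le L$ be the submodule generated by the relators of $\Gamma$. Then $L/L_0$ is the abelianisation of the kernel of $\Gamma \to G$. Let $z, \gamma \in L/L_0$ be the classes of $g^p$ and $c$. We have $gz=z$ and $g\gamma = 4\gamma$.

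We claim that $q\gamma=0$. By \eqref{eq:Gamma}, the class of $a_i^q$ is $(1-a_i)z$. Since $c^q = [a_1^q,a_2]$ and $c^{-q} = [a_2^q,a_1]$, it follows that
\[ q\gamma = (1-a_2)(1-a_1)z, \qquad -q\gamma = (1-a_1)(1-a_2)z. \]
The elements $a_1$ and $a_2$ commute in $G$, so $2q\gamma=0$. Also $g^p=1$ in $G$, so $(4^p-1)\gamma=0$ and $\gamma$ has odd order. This proves the claim.

The last relator of $\PP_s$ has class $s\gamma-z$, and the claim gives
\[ u \cdot (s'\gamma-z) = \psi(u)s'\gamma - \varepsilon(u)z = s\gamma - z. \]
Let $e_1, \dots, e_n$ be the $2$-cells given by the relators of $\Gamma$, and let $e$ and $e'$ be the remaining $2$-cells of $X_s$ and $X_{s'}$ respectively. We have shown that there are $\lambda_i \in \Z G$ such that $e$ and $ue' + \sum_i \lambda_i e_i$ have the same image in $L$. Define $f_2(e_i)=e_i$ and $f_2(e) = ue' + \sum_i \lambda_i e_i$. The matrix of $f_2$ is triangular with diagonal $(1, \dots, 1,u)$, so the result follows from Lemma \ref{lemma:realise-chain}.
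\end{proof}

\section{Simple homotopy classification over finite groups} \label{section:finite}

\subsection{The action of $\Aut(G)$}

Regard $\Lambda$ as a right $\Z G$-module via $\psi$. We begin by identifying the homology group on which the automorphisms will be compared.

\begin{lemma} \label{lemma:H2}
The inclusion $V \le G$ induces an isomorphism $\ext^2 V = H_2(V;\Z) \to H_2(G;\Lambda)$.
\end{lemma}

\begin{proof}
Since $p \in \Lambda^\times$, the functor $A \mapsto A/(g-4)A$ is exact on $\Lambda[C_p]$-modules. Applying it to the complex which computes $H_*(V;\Lambda)$ from a free $\Z G$-resolution of $\Z$ gives
\[ H_2(G;\Lambda) = H_2(V;\Lambda)/(g-4)H_2(V;\Lambda), \]
where $g$ acts through conjugation on $V$. The universal coefficient theorem gives a natural exact sequence
\[ 0 \to \ext^2 V \to H_2(V;\Lambda) \to V \to 0. \]
Here $g$ acts by $4$ on the left hand term and by $2$ on the right hand term. As $4-2$ is a unit, the functor leaves the first unchanged and kills the second.
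\end{proof}

\begin{lemma} \label{lemma:kappa}
There is a decomposition of based complexes $C(X_s) = D \oplus H_s$ over $\Lambda$, where $D$ is contractible and independent of $s$, and $H_s = H_2(X_s;\Lambda)$ lies in degree two. The natural map
\[ \kappa_s : H_s \to H_2(G;\Lambda) \cong \ext^2 V \]
has determinant $\pm s$ with respect to the basis $\{a_i \wedge a_j\}_{i<j}$. In particular, $X_s$ is $\psi$-Cockcroft.
\end{lemma}

\begin{proof}
Write $dg, da_1, \dots, da_d$ for the $1$-cells. Then $\partial(dg)=3$ and $\partial(da_i)=0$. By Fox calculus, the cell with relator $ga_ig^{-1}a_i^{-2}$ has boundary $2\,da_i$. These $d$ cells and the $1$-skeleton therefore span a contractible complex $D$.

The other $\binom{d}{2}$ cells have boundary zero. Indeed, $\psi$ kills the Fox derivatives of $[a_i,a_j]$, and it sends $\partial g^p/\partial g$ to $(4^p-1)/3 = 0 \in \Lambda$. Let $H_s$ be the span of these cells.

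We compute $\kappa_s$ using \eqref{eq:hopf}. The class of $[a_i,a_j]$ in $\Lambda \otimes_{\Z G} L$ is represented by a torus, and corresponds to $a_i \wedge a_j$. The class of $g^p$ in $L$ is fixed by $g$, so its image in $\Lambda \otimes_{\Z G} L$ is killed by $\psi(g)-1=3$ and hence is zero. Thus $\kappa_s$ sends the basis of $H_s$ to
\[ a_i \wedge a_j \quad ((i,j) \ne (1,2),(3,4)), \qquad a_3 \wedge a_4 - a_1 \wedge a_2, \qquad s\,(a_1 \wedge a_2). \qedhere \]
\end{proof}

We identify $K_1(\Lambda)/\pm\psi(G)$ with $\Lambda^\times/T$ using the determinant.

\begin{prop} \label{prop:action}
Every $\theta \in \Aut(G)$ preserves $V$ and satisfies $\psi \circ \theta = \psi$. Furthermore
\[ \tau_\psi(\theta X_s, X_{s'}) = \det(\theta|_V)^{d-1} \cdot s/s' \ \in \Lambda^\times/T. \]
\end{prop}

\begin{proof}
The subgroup $V=[G,G]$ is characteristic. Applying $\theta$ to the relation $gvg^{-1}=v^2$ shows that $\theta(g)$ also acts on $V$ as multiplication by $2$. Since $C_p$ acts faithfully, this gives $\theta(g) \in gV$ and so $\psi \circ \theta = \psi$. In particular, $C(\theta X_s) = C(X_s)$.

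Let $f : X_s \to X_{s'}$ be a map which induces $\theta$. The isomorphism in Lemma \ref{lemma:H2} is natural, so
\[ \kappa_{s'} \circ H_2(f) = \ext^2(\theta|_V) \circ \kappa_s. \]
The determinant of $\ext^2(\theta|_V)$ is $\det(\theta|_V)^{d-1}$. By Lemma \ref{lemma:kappa}, it follows that $\det H_2(f) = \pm\det(\theta|_V)^{d-1} s/s'$. The inclusions $H_s \to C(X_s)$ and $H_{s'} \to C(X_{s'})$ have the same based cokernel $D$, and so have the same torsion. The result now follows from \eqref{eq:homology}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $f : X_s \to X_{s'}$ be any homotopy equivalence, and let $\theta$ be the automorphism it induces. By hypothesis, $\det(\theta|_V)^{d-1} \in T$. Propositions \ref{prop:properties} (ii) and \ref{prop:action} then give
\[ \psi_*\tau(f) = s/s' \in \Lambda^\times/T. \]
If $f$ is simple, we conclude that $s/s' \in T$. In general, $\psi$ factors through the commutative ring $\Z[G/V] = \Z[C_p]$, and taking the determinant over this ring shows that $s/s' \in U$.

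For the converses, first note that $X_{s'}$ and $X_{-s'}$ are isomorphic as CW-complexes. Indeed, interchanging $a_1$ with $a_2$ and $a_3$ with $a_4$ takes $\PP_{s'}$ to $\PP_{-s'}$, up to reordering, inverting and cyclically permuting relators. If $s/s' \in U$ then, after changing the sign of $s'$ if necessary, we have $s = \psi(u)s'$ for a unit $u$ with $\varepsilon(u)=1$. Hence $X_s \simeq X_{s'}$ by Proposition \ref{prop:existence}. If $s/s' \in T$, then we can take $u$ to be a power of $h$, and the equivalence is simple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose a prime $p \ge 2m+1$ and let $d = 1 + |\Lambda^\times|$, so that Theorem \ref{thm:B} applies. For odd $j$ with $1 \le j \le p-2$, put $s_j = (2^j+1)/3$. It suffices to show that these $(p-1)/2$ integers lie in $U$ and are distinct modulo $T$.

Let $\eta = -h \in \Z[C_p]$ and $u_j = 1 + \eta + \dots + \eta^{j-1}$, so that $\psi(u_j)=s_j$. Since $\eta^p=-1$, any $2p$ consecutive powers of $\eta$ sum to zero. If $l \ge 1$ satisfies $jl \equiv 1 \bmod 2p$, then
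\[ u_j \cdot (1 + \eta^j + \dots + \eta^{j(l-1)}) = 1 + \eta + \dots + \eta^{jl-1} = 1. \]
Hence $u_j$ is a unit and $s_j \in U$.

Now suppose that $2^j+1 \equiv \pm 2^i(2^{j'}+1) \bmod q$. Write each non-zero residue modulo $2^p-1$ as a string of $p$ binary digits. Multiplication by $2$ rotates the string, and negation exchanges zeros and ones. The left hand side has two ones and $p-2 \ne 2$, so the sign is positive. Comparing the cyclic distance between the two ones gives $j=j'$ or $j+j'=p$. The latter is impossible since $j$, $j'$ and $p$ are all odd.
\end{proof}

\section{Doubles of Cockcroft complexes} \label{section:doubles}

We now return to an arbitrary finitely presented group $G$ and a homomorphism $\varphi : \Z G \to R$. Assume that the commutative ring $R$ has an involution with $\ol{\varphi(x)} = \varphi(x^{-1})$ for $x \in G$. The conjugate transpose then defines an involution $\tau \mapsto \ol\tau$ on $K_1(R)$.

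Let $N$ be a smooth regular neighbourhood in $\R^5$ of a (triangulated) polarised finite $2$-complex $X$, so that $M(X) = \partial N$. The inclusion $X \to N$ is a simple homotopy equivalence, and $N$ is built from $\partial N$ by attaching handles of index at least three. Hence $\partial N \to N$ is $2$-connected. This polarises $M(X)$ and, since $X$ is $2$-dimensional, it shows that $\partial N \to N$ has a right homotopy inverse.

We will use the following result of Kreck--Schafer \cite[Section 2]{KS84} (see also \cite[Section 1]{HaN24}).

\begin{prop} \label{prop:KS}
If $X$ and $X'$ are homotopy equivalent finite $2$-complexes, then $M(X)$ and $M(X')$ are smoothly $h$-cobordant.
\end{prop}

A homotopy equivalence of doubles need not come from one of the underlying complexes. For Cockcroft complexes, its torsion over $R$ is nonetheless determined by them.

\begin{prop} \label{prop:doubles}
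Let $X$ and $X'$ be $\varphi$-Cockcroft and let $f : M(X) \to M(X')$ be a polarised homotopy equivalence. Then
\[ \varphi_*\tau(f) = \tau_\varphi(X,X') - \ol{\tau_\varphi(X,X')}. \]
\end{prop}

\begin{proof}
Write $M = M(X) = \partial N$ and let $i : M \to N$ be the inclusion. We use primes for the corresponding objects for $X'$, and the same letter for a map and the chain map it induces over $R$. Choose orientations.

Cap product with the fundamental classes gives simple chain homotopy equivalences
\[ D_M : C(M)^{4-*} \to C(M), \qquad C(N)^{5-*} \to C(N,M) \]
which are compatible with the boundary map up to sign \cite[Theorem 2.1]{Wa99}. The second identifies the mapping cone of $i$ with $C(N)^{5-*}$, up to simple equivalence. We obtain an exact triangle
\[ C(N)^{4-*} \xrightarrow{\ \delta\ } C(M) \xrightarrow{\ i\ } C(N) \longrightarrow C(N)^{5-*}, \qquad \delta = \pm D_M \circ i^*, \]
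in the homotopy category of chain complexes. Since $i$ has a right homotopy inverse, $\delta$ has a left homotopy inverse. The same holds for $\delta'$.

Choose a polarised map $v : N \to N'$. It induces a chain homotopy equivalence with torsion $\tau_\varphi(X,X')$. Since $N' \simeq X'$, Lemma \ref{lemma:unique} gives a chain homotopy $i'f \simeq vi$. The induced map of mapping cones yields a chain homotopy equivalence $e : C(N)^{4-*} \to C(N')^{4-*}$ such that
\[ f\delta \simeq \delta' e, \qquad \varphi_*\tau(f) = \tau(v) + \tau(e). \]
As $f$ has degree $\pm 1$, we have $f D_M f^* \simeq \pm D_{M'}$. Therefore
\[ \delta' e v^* \simeq f \delta v^* = \pm f D_M (vi)^* \simeq \pm f D_M f^* (i')^* \simeq \pm D_{M'} (i')^* = \pm\delta'. \]
Cancelling $\delta'$ gives $ev^* \simeq \pm\id$. Since $4$ is even, the dual map $v^* : C(N')^{4-*} \to C(N)^{4-*}$ has torsion $\ol{\tau(v)}$. Hence $\tau(e) = -\ol{\tau(v)}$, as required.
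\end{proof}

\section{Nil groups and the action of automorphisms} \label{section:nil}

To apply Proposition \ref{prop:doubles}, we need torsions $\tau$ for which the elements $\tau - \ol\tau$ lie in infinitely many orbits. As in \cite{NNP23}, these come from the group $NK_1(A) = \Ker(K_1(A[a]) \to K_1(A))$, where the map sends $a \mapsto 0$. We use the following known results.

\begin{prop} \label{prop:nil-facts}
Let $A$ be a commutative ring.
\begin{enumerate}[\normalfont (i)]
\item Every element of $NK_1(A)$ has the form $[1-\nu a]$ for a nilpotent matrix $\nu$ over $A$. If $A$ is regular Noetherian, then $NK_1(A)=0$.
\item The inclusions of $A[a]$ and $A[a^{-1}]$ induce an injection $NK_1(A) \oplus NK_1(A) \to K_1(A[a^{\pm 1}])$.
\item For $n \ge 1$, the natural map $NK_1(A) \otimes \Z[1/n] \to NK_1(A[1/n])$ is an isomorphism.
\item If $n$ is not square-free, then $NK_1(\Z[C_n]) \ne 0$.
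\end{enumerate}
\end{prop}

Parts (i) and (ii) can be found in \cite[Chapter XII]{Ba68}, and (iii) in \cite{We81}. For (iv), which we need only for $n=25$, see \cite{Ma75} and \cite{NNP23}.

Let $Q = \langle g \rangle \times \langle a \rangle \times \langle b \rangle \cong C_{150} \times \Z^2$. For the rest of the article, let
\[ R = \Z[\tfrac16][Q]/(g^{50}-g^{25}+1) = S[a^{\pm 1},b^{\pm 1}], \qquad S = \Z[\tfrac16,\zeta_6][C_{25}]. \]
Here $g^{25}$ corresponds to the primitive sixth root of unity $\zeta_6$, and $C_{25}$ is generated by $g^{36}$. An automorphism of $Q$ sends $g^{25}$ to $g^{\pm 25}$, and so preserves the defining ideal. Hence $\Aut(Q)$ acts on $R$. Inversion in $Q$ defines an involution on $R$ which commutes with this action. The determinant gives an $\Aut(Q)$-invariant splitting $K_1(R) = R^\times \oplus SK_1(R)$.

\begin{lemma} \label{lemma:nu}
There is a nilpotent matrix $\nu$ over $\Z[C_{25}]$ such that $[1-\nu a] \in NK_1(S)$ is non-zero and has order a power of $5$.
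\end{lemma}

\begin{proof}
The ring $\Z[\frac15][C_{25}]$ is a product of Dedekind domains. By Proposition \ref{prop:nil-facts}, it follows that $NK_1(\Z[C_{25}])$ is a non-zero $5$-primary torsion group, and that it injects into $NK_1(\Z[\frac16][C_{25}])$. The ring $S$ is free of rank two over $\Z[\frac16][C_{25}]$, so extension followed by restriction of scalars is multiplication by $2$. Hence $NK_1(\Z[C_{25}])$ injects into $NK_1(S)$, and any non-zero element gives a suitable $\nu$.
\end{proof}

Fix such a matrix $\nu$. Let $\mathcal{K}$ be the infinite set of primes $k>5$ for which $\nu^k=0$. For $k \ge 1$, define
\[ x_k = [1-\nu a^k], \qquad y_k = x_k - \ol{x_k} \ \in K_1(R). \]
These lie in $SK_1(R)$, since $R$ is reduced and $\nu$ is nilpotent. The following uses the transfer argument of Farrell \cite{Fa77}.

\begin{prop} \label{prop:orbits}
The elements $y_k$ for $k \in \mathcal{K}$ lie in pairwise distinct $\Aut(Q)$-orbits.
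\end{prop}

\begin{proof}
The elements $x_1$ and $\ol{x_1} = [1-\ol\nu^{\,T}a^{-1}]$ come from the two different copies of $NK_1(S)$ in $K_1(S[a^{\pm 1}])$, and $S[a^{\pm 1}]$ is a retract of $R$. Hence $y_1$ is non-zero and has order a power of $5$.

For $k \in \mathcal{K}$, let $R_k = S[a^{\pm k},b^{\pm k}]$. This subring is spanned by the torsion elements of $Q$ multiplied by the $k$th powers, and so is preserved by $\Aut(Q)$. The ring $R$ is free of rank $k^2$ over $R_k$, and restriction of scalars defines an $\Aut(Q)$-equivariant homomorphism
\[ \tr_k : K_1(R) \to K_1(R_k). \]
It suffices to show that $\tr_k(y_k) \ne 0$ and that $\tr_k(y_j)=0$ for $j \in \mathcal{K} \setminus \{k\}$.

The matrices which define $y_k$ have entries in $R_k$, and so define an element $y_k' \in K_1(R_k)$ with $\tr_k(y_k) = k^2y_k'$. The isomorphism $R \to R_k$ given by $a \mapsto a^k$, $b \mapsto b^k$ takes $y_1$ to $y_k'$. Since $k \ne 5$, we get $\tr_k(y_k) \ne 0$.

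Now let $j \ne k$. In the $R_k$-basis $\{a^mb^n\}_{0 \le m,n<k}$ of $R$, multiplication by $a^j$ is the sum of $k$ copies of a monomial matrix $P$. Since $j$ is coprime to $k$, the underlying permutation of $P$ is a $k$-cycle, and the product of its non-zero entries is $a^{jk}$. Elementary block operations along this cycle reduce $1-\nu \otimes P$ to the sum of an identity matrix and $1-\nu^ka^{jk}$. As $\nu^k=0$, this gives $\tr_k(x_j)=0$. The same argument applies to $\ol{x_j}$.
\end{proof}

\section{Infinite families of $2$-complexes and $4$-manifolds} \label{section:infinite}

\subsection{A Cockcroft complex over $R$}

Let $c=[a,b]$, and let $W$ be the complex of the presentation
\[ G_0 = \langle\, g,a,b \mid r_1 = [g^3,a], \ \ r_2 = [g^{50},b], \ \ r_3 = [c,g^{25}]g^{-150} \,\rangle. \]
Then $G_0^{\ab}=Q$, and we let $\varphi : \Z G_0 \to R$ be the natural map.

The first two relators make $g^{150}$ central. The third says that $cg^{25}c^{-1} = g^{175}$, and taking sixth powers gives $g^{900}=1$. Since $g^{36}$ commutes with $a$, there is for each $k \ge 1$ a homomorphism
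\[ \iota_k : C_{25} \times \langle a \rangle \to G_0 \]
which sends the generator of $C_{25}$ to $g^{36}$ and sends $a$ to $a^k$. It satisfies $[\varphi\iota_k(1-\nu a)] = x_k$.

\begin{lemma} \label{lemma:W}
The complex $W$ is $\varphi$-Cockcroft. The homology of $C(W)$ is a free module of rank one in degree two, and the torsion of its inclusion into $C(W)$ lies in $R^\times$.
\end{lemma}

\begin{proof}
In $R$ we have $g^{75}=-1$, so $g-1$, $g^3-1$ and $g^{25}-1$ divide $2$. Also $g^{50}-1$ divides $3$. Thus all four are units.

Let $F$ be the free group on $g,a,b$, let $K$ be the kernel of $F \to G_0$ and let $L=K^{\ab}$. Define $\rho : F \to \GL_3(R)$ by
\[
\rho(g) = \begin{pmatrix} g & 0 & 0 \\ 0 & g^{51} & 0 \\ 0 & 0 & 1 \end{pmatrix}, \qquad
\rho(a) = \begin{pmatrix} a & 1 & 0 \\ 0 & 1 & 0 \\ 0 & 0 & 1 \end{pmatrix}, \qquad
\rho(b) = \begin{pmatrix} b & 0 & 0 \\ 0 & b & 1 \\ 0 & 0 & 1 \end{pmatrix}.
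\]
Let $E(x)$ be the elementary matrix with $x$ in position $(1,3)$. Then $\rho(w)E(x)\rho(w)^{-1} = E(\varphi(w)x)$ for $w \in F$, and multiplying out gives $\rho(c) = E(1)$. The matrices $\rho(g^3)$ and $\rho(g^{50})$ are diagonal with entries $(g^3,g^3,1)$ and $(g^{50},1,1)$, and $\rho(g^{150})=1$. Therefore
\[ \rho(r_1)=\rho(r_2)=1, \qquad \rho(r_3) = E(1-g^{25}). \]
It follows that $\rho(K) \subseteq E(R)$, and that $\rho$ induces a $\Z G_0$-homomorphism $\lambda : L \to R$. Together with the Fox derivatives with respect to $a$ and $b$, this gives a homomorphism $L \to R^3$ for which
\[ r_1 \mapsto (g^3-1,0,0), \qquad r_2 \mapsto (0,g^{50}-1,0), \qquad r_3 \mapsto (*,*,1-g^{25}), \]
with $\lambda$ as the last coordinate. Hence the composition $C_2(W) \to R \otimes_{\Z G_0} L \to R^3$ is an isomorphism, and so the first map is injective. Since $\pi_2(W)$ maps to zero in $L$, it maps to zero in $C_2(W)$.

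For the second statement, replace the basis elements $da$ and $db$ of $C_1(W)$ by the cycles
\[ da' = da - \frac{a-1}{g-1}\,dg, \qquad db' = db - \frac{b-1}{g-1}\,dg. \]
The cells of $r_1$ and $r_2$ have boundaries $(g^3-1)da'$ and $(g^{50}-1)db'$. Subtracting multiples of these cells from the third makes it a cycle. After these elementary changes of basis, $C(W)$ is the sum of a copy of $R$ in degree two and three complexes $R \to R$ given by multiplication by units.
\end{proof}

\subsection{Realising the torsions}

Let $\Theta$ be the $2$-skeleton of the $4$-torus, which is the complex of the presentation $\langle t_1, \dots, t_4 \mid [t_i,t_j] \ (i<j) \rangle$. For $r \ge 0$, let $Y$ be the wedge of $W$ with $r$ copies of $\Theta$, and let
\[ G = \pi_1(Y) = G_0 \ast A_1 \ast \dots \ast A_r, \qquad A_l \cong \Z^4. \]
The point of the following is that one value of $r$ works for all $k$.

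\begin{prop} \label{prop:realise}
There exists $r \ge 0$ such that, for every $k \ge 1$, there is a finite $2$-complex $Y_k$ and a homotopy equivalence $f_k : Y_k \to Y$ with $\tau(f_k) = \pm[\iota_k(1-\nu a)]$. The sign is independent of $k$.
\end{prop}

\begin{proof}
Let $\nu$ have size $n$, let $H = C_{25} \times \langle a \rangle$ and let $F_n$ be the free group on $z_1, \dots, z_n$. Let $J$ be the normal closure of $F_n$ in $H \ast F_n$. Then $J^{\ab}$ is the free $\Z H$-module on the $z_i$. Choose $w_1, \dots, w_n \in J$ whose classes are the rows of $1-\nu a$. This matrix is invertible, so the $w_i$ generate $J^{\ab}$. Hence each $z_i$ is a product of conjugates of the $w_j^{\pm 1}$ and of commutators of elements of $J$. Let $[u_1,v_1], \dots, [u_r,v_r]$ be all the commutators which are used. This defines $r$.

Extend $\iota_k$ to $H \ast F_n \to G_0 \ast F_n$ by the identity on $F_n$. Represent the images of the $w_i$, $u_l$ and $v_l$ by words which are products of conjugates of the $z_j^{\pm 1}$. Let $Y_k$ be the complex of the presentation obtained from that of $G_0$ by adding generators $z_1, \dots, z_n$, relators $\iota_k(w_1), \dots, \iota_k(w_n)$ and, for each $1 \le l \le r$, four generators $t_{l,1}, \dots, t_{l,4}$ and six relators
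\[ [t_{l,1},t_{l,2}]\,\iota_k(u_l)^{-1}, \qquad [t_{l,3},t_{l,4}]\,\iota_k(v_l)^{-1}, \qquad [t_{l,i},t_{l,j}] \quad (i \le 2 < j). \]
These six relators imply that $\iota_k(u_l)$ commutes with $\iota_k(v_l)$. By the choice of the $u_l$ and $v_l$, it follows that every $z_i$ is trivial in $\pi_1(Y_k)$. Hence killing the $z_i$ defines an isomorphism $\pi_1(Y_k) \to G$.

Deleting the letters $z_i$ makes the relators $\iota_k(w_i)$ freely trivial, and turns the remaining relators into those of $Y$. We therefore obtain a map $f_k : Y_k \to Y$ which induces this isomorphism. On the chain complexes of the universal covers, it kills the $1$-cells $z_i$ and the $2$-cells $\iota_k(w_i)$, and takes the other cells bijectively to the cells of $Y$. Its kernel is the based complex $\Z G^n \to \Z G^n$, in degrees two and one, with matrix $\iota_k(1-\nu a)$. This is contractible, so $f_k$ is a homotopy equivalence with the stated torsion.
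\end{proof}

Fix this value of $r$, and extend $\varphi$ to $\Z G$ by sending each $A_l$ to $1$. The wedge of a $K(G_0,1)$ having $2$-skeleton $W$ with $r$ copies of the $4$-torus is a $K(G,1)$ with $2$-skeleton $Y$. Its third differential vanishes over $R$, by Lemma \ref{lemma:W} and because the cellular differentials of a torus vanish for trivial coefficients. Hence $Y$ is $\varphi$-Cockcroft. We polarise $Y_k$ using $f_k$, so that it is $\varphi$-Cockcroft as well.

\subsection{Proof of Theorem \ref{thm:C}}

For a $\varphi$-Cockcroft complex $X$, let $\sigma(X) \in SK_1(R)$ be the image of $\tau_\varphi(X,Y)$ under the projection which kills $R^\times$. By Propositions \ref{prop:properties} (ii) and \ref{prop:realise}, we have $\sigma(Y_k) = \pm x_k$, with a sign which is independent of $k$. It remains to determine the action of $\Aut(G)$.

\begin{prop} \label{prop:action-infinite}
Every $\theta \in \Aut(G)$ induces an automorphism of $Q$, and so an automorphism $\theta_R$ of $R$ with $\varphi \circ \theta = \theta_R \circ \varphi$. If $X$ is $\varphi$-Cockcroft, then so is $\theta X$, and
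\[ \sigma(\theta X) = (\theta_R)_*\sigma(X). \]
\end{prop}

\begin{proof}
The group $G_0$ has no free factor isomorphic to $\Z^4$, since its abelianisation has rank two. By the uniqueness of the Grushko decomposition, $\theta$ therefore permutes the conjugacy classes of $A_1, \dots, A_r$. Hence it induces automorphisms of $G_0$, of $Q$ and of $R$. By Proposition \ref{prop:properties} (iii), it now suffices to show that $\sigma(\theta Y)=0$.

The based complex $C(Y)$ is the sum of $C(W)$ and of complexes with zero differential which come from the copies of $\Theta$. By Lemma \ref{lemma:W}, we have $H_0(Y;R)=0$ and
\[ H_1(Y;R) = \bigoplus_{l=1}^r R \otimes A_l, \qquad H_2(Y;R) = R \oplus \bigoplus_{l=1}^r R \otimes \ext^2 A_l, \]
and the inclusion of the homology into $C(Y)$ has torsion in $R^\times$. Extending scalars along $\theta_R$ gives the same description for $\theta Y$. Let $f : \theta Y \to Y$ be a polarised map. By \eqref{eq:homology}, we need only show that the classes of $H_1(f)$ and $H_2(f)$ in $K_1(R)$ lie in $R^\times$.

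Since both complexes are $\varphi$-Cockcroft, these are the maps which $\theta$ induces on group homology. The restriction of $\theta$ to $A_l$ is an isomorphism $\beta_l : A_l \to A_{l'}$, for some $l'$, followed by conjugation by an element $w \in G$. Hence, for $j=1,2$, the map $H_j(f)$ sends $R \otimes \ext^j A_l$ to $R \otimes \ext^j A_{l'}$ by $\varphi(w)^{\pm 1} \otimes \ext^j\beta_l$. This is a unit times an invertible integer matrix, so its class lies in $R^\times$ because $SK_1(\Z)=0$. Permuting the summands contributes only a sign. This deals with $H_1(f)$. The matrix of $H_2(f)$ is block triangular, and its one remaining diagonal block is an automorphism of a free module of rank one. That is also a unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Consider the complexes $Y_k$ for $k \in \mathcal{K}$. They are all homotopy equivalent to $Y$, so their doubles are smoothly $h$-cobordant by Proposition \ref{prop:KS}.

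Let $j,k \in \mathcal{K}$, and suppose that there is a simple homotopy equivalence $M(Y_j) \to M(Y_k)$. If it induces $\theta \in \Aut(G)$, then it is a polarised equivalence $M(\theta Y_j) \to M(Y_k)$. By Propositions \ref{prop:properties} (i) and \ref{prop:action-infinite}, the image of $\tau_\varphi(\theta Y_j,Y_k)$ in $SK_1(R)$ is
\[ \xi = \sigma(\theta Y_j) - \sigma(Y_k) = \pm\big((\theta_R)_*x_j - x_k\big). \]
Proposition \ref{prop:doubles} gives $\xi - \ol\xi=0$. Since $\theta_R$ commutes with the involution, this says that $(\theta_R)_*y_j = y_k$. Hence $j=k$ by Proposition \ref{prop:orbits}, which proves (ii).

Finally, suppose that there is a simple homotopy equivalence $Y_j \to Y_k$ which induces $\theta$. Then $\xi=0$ by Proposition \ref{prop:properties} (ii). Once again $(\theta_R)_*y_j=y_k$ and so $j=k$, which proves (i).
\end{proof}

\end{document}
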